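\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\db}{\overline\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}


\begin{document}

\title{Recovery of integrable and distributional potentials in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
A compactly supported complex potential $v\in L^1+H^{-1}$ in the two-dimensional Schr\"odinger equation is reconstructed from the Cauchy data of solutions. The only further assumption is that the quadratic form of $\Re v$ is bounded from below, relative to $-\Delta$, with a constant $a<1$. This covers all potentials in $L\log L$, measures of the Kato class, distributions in $H^{-s}$ with $s<1$, and all $v\in L^1$ with $(\Re v)_-\in L\log L$. The result is sharp: uniqueness fails for real potentials that satisfy the form bound with every $a>1$ and belong to $L(\log L)^\gamma$ for every $\gamma<1$. The main new tool is an $H^1$ estimate for the logarithm of a complex-valued solution.
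\end{abstract}

\textbf{Key words:} inverse boundary value problem, Faddeev solutions, Bukhgeim solutions, Riccati equation, singular potentials.

\section{Introduction}

We study the recovery of the potential $v$ in the equation
\begin{equation}\label{eq}
(-\Delta+v)u=0,\qquad x\in\cO\subset\R^2,
\end{equation}
from the set $\mathcal C_v$ of the Cauchy data of its solutions on $\partial\cO$. If the Dirichlet problem is uniquely solvable, then $\mathcal C_v$ is the graph of the Dirichlet-to-Neumann map $\Lambda_v$; this solvability will not be required. The potential is a complex-valued distribution, and $\cO$ is a disc containing its support. Other domains and a non-zero energy are discussed in Remark 1 below. We identify $x=(x_1,x_2)$ with $z=x_1+ix_2$ and write $(\nabla w)^2$ for $\nabla w\cdot\nabla w$, without conjugation.

The reconstruction uses two kinds of exponentially growing solutions, one after the other. The first is the Faddeev solution $\psi\sim e^{kz}$ of (\ref{eq}). It is needed for a single large $k$, so exceptional points play no role. We will show that for most $k$ it has the form $\psi=e^W$ with $W\in H^1_{loc}$. Division by $\psi$ then turns (\ref{eq}) into the first order system
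\begin{equation}\label{dirac}
\db\Psi_1=q\Psi_2,\qquad \partial\Psi_2=r\Psi_1,
\end{equation}
whose coefficients $q=-\partial W$, $r=-\db W$ are square integrable, although $v$ need not be a function. The second kind are the solutions $\Psi$ of (\ref{dirac}) with a quadratic phase. Their behavior at infinity defines scattering data $h,h^*$, from which $r$ and $q$ are obtained as limits. Thus the procedure is
\begin{equation}\label{dia}
\mathcal C_v\to\psi|_{\R^2\setminus\cO}\to\Psi|_{\R^2\setminus\cO}\to (h,h^*)\to(q,r)\to v=4(qr-\db q).
\end{equation}
The main difficulty is the existence of $W$. For complex $v$ there is no maximum principle to keep a solution away from zero, and our solutions may be unbounded.

Let us recall what is known. Nachman \cite{N} reconstructed potentials of conductivity type in $L^p$, $p>1$, and Isakov and Nachman \cite{IN} treated real $L^p$-potentials for which the Dirichlet operator is positive. Lakshtanov and Vainberg \cite{LV} extended the $\db$-method to real $L^p$-potentials, $p>1$, with exceptional points. Their theorem recovers a generic potential in a neighborhood of a given point. Quadratic phases were introduced by Bukhgeim \cite{B}. They gave uniqueness in $L^p$ for $p>2$ \cite{BIY} and for $p>4/3$ \cite{BTW}, and reconstruction in $H^{1/2}$ \cite{AFR} and in $H^s$, $s>0$ \cite{T}. The strongest results for general potentials that we know of are due to C\^arstea and Wang \cite{CW} and to Feizmohammadi \cite{F}, who independently proved uniqueness for all complex $v\in L^p$, $p>1$.

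For the conductivity equation, the system (\ref{dirac}) was used by Brown and Uhlmann \cite{BU}. Nachman, Regev and Tataru \cite{NRT} recovered positive conductivities with logarithm in $H^1$, which corresponds to real $W$. Complex Lipschitz conductivities were treated with quadratic phases in \cite{LTV}. In three dimensions, uniqueness is known for the Kato class \cite{Bo}.

The present paper settles the endpoint $p=1$. Every complex $v\in L^1$ is recovered if the negative part of $\Re v$ is in $L\log L$, and $L\log L$ cannot be replaced by $L(\log L)^\gamma$ with any $\gamma<1$. The positive statement is a particular case of Theorem \ref{main}, which is global, involves no genericity, and applies to distributions.

Several ingredients come from earlier work. The representation of a semibounded real potential through a Riccati equation is classical; see \cite{KPST,JMV} for distributions. What is new in Theorem \ref{ric} is the complex case. Averaging in $k$ is an idea of Haberman and Tataru \cite{HT}. Averaging over the center of the quadratic phase appears in \cite{BTW,T}. It was carried through all Born terms in \cite{CW}, by completing a square and pairing two oscillatory Cauchy transforms, and both devices are used in Lemma \ref{buk}. The counterexample is related to the failure of unique continuation for $L^1$-potentials \cite{KN,KT}, and it is built from the usual approximations of point interactions \cite{AGHH}. In higher dimensions, singular potentials that shield a subdomain appear in \cite{GLU} and in one of the arXiv versions of \cite{CJLT}.

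Apart from standard inequalities and elliptic regularity, the proofs are self-contained. Some routine verifications are placed in the Appendix.

\section{Main results}

We write $\|\cdot\|_p$ for the norm in $L^p(\R^2)$, $\|\cdot\|=\|\cdot\|_2$, and $\|\varphi\|^2_{H^1}=\|\varphi\|^2+\|\nabla\varphi\|^2$. All pairings are bilinear. A distribution $v$ with compact support in $\cO$ is called {\it admissible} if $v\in L^1(\R^2)+H^{-1}(\R^2)$ and there are constants $0<a<1$ and $b\geq0$ such that
\begin{equation}\label{gar}
\Re\langle v,|\varphi|^2\rangle\geq-a\|\nabla\varphi\|^2-b\|\varphi\|^2,\qquad \varphi\in C_0^\infty(\R^2).
\end{equation}
This condition does not involve $\Im v$. It is checked in the Appendix, part II, that the following complex potentials with compact support in $\cO$ are admissible:
\begin{itemize}
\item all $v\in L^1$ with $(\Re v)_-\in L\log L$, in particular all $v\in L\log L$ and all $v\in L^p$, $p>1$;
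\item all measures of the Kato class;
\item all $v\in H^{-s}$, $s<1$.
\end{itemize}

Let $\cA=H^1\cap L^\infty$. The pairing $\langle v,\phi\rangle$ is defined for $\phi\in\cA$, and
\begin{equation}\label{bc}
\langle v,\phi_n\rangle\to\langle v,\phi\rangle\quad\text{if $\phi_n$ is bounded in $\cA$ and $\phi_n\to\phi$ a.e.}
\end{equation}
In particular, (\ref{gar}) extends to $\varphi\in\cA$. In the spirit of the theory of equations with data in $L^1+H^{-1}$ \cite{BGO}, we call $u\in H^1_{loc}(\Omega)$ a {\it solution} of $(-\Delta+v)u=f\in L^2_{loc}(\Omega)$ if
\begin{equation}\label{sol}
\int\nabla u\cdot\nabla\phi+\langle v,u\phi\rangle=\int f\phi
\end{equation}
for every $\phi\in\cA$ with compact support in $\Omega$ such that $u\phi\in\cA$. This notion is local and linear. It coincides with the usual one if $v$ is {\it form-bounded}, i.e.,
\[
|\langle v,\varphi_1\varphi_2\rangle|\leq C\|\varphi_1\|_{H^1}\|\varphi_2\|_{H^1},
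\]
and also if $v$ and $vu$ are integrable (Appendix, part I). Potentials in $L\log L$, in the Kato class, or in $H^{-s}$, $s<1$, are form-bounded.

Solutions of (\ref{eq}) are harmonic outside $\supp v$, and we put
\[
\mathcal C_v=\{(u,\partial_\nu u)|_{\partial\cO}:\ u\in H^1(\cO)\text{ solves (\ref{eq})}\}\subset H^{1/2}(\partial\cO)\times H^{-1/2}(\partial\cO).
\]
Thus a function that is harmonic outside $\overline\cO$, and is of class $H^1$ up to $\partial\cO$, extends to $\cO$ as a solution if and only if its Cauchy data belong to $\mathcal C_v$.

The first theorem is the basis of the reconstruction.

\begin{theorem}\label{ric}
For each admissible $v$ there are $w\in H^1$ and $c\in L^2$ with compact supports in $\cO$ such that $e^w-1\in H^1$ and
\begin{equation}\label{miura}
v=\Delta w+(\nabla w)^2+c.
\end{equation}
\end{theorem}

Let us define the objects in (\ref{dia}). A {\it Faddeev solution} is a solution $\psi$ of (\ref{eq}) in $\R^2$ with
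\begin{equation}\label{fad}
e^{-kz}\psi-1\in L^4(\R^2\setminus\cO),\qquad k\in\C\setminus\{0\}.
\end{equation}
Fix a disc $B\supset\overline\cO$. If $\psi=e^W$ with $W\in H^1_{loc}$, we put
\begin{equation}\label{qr}
q=-\partial W,\quad r=-\db W\quad\text{in }B,\qquad q=r=0\quad\text{outside }B.
\end{equation}
For $\tau>0$ and $\zeta\in\C$, a {\it Bukhgeim solution} is a solution $\Psi\in L^4_{loc}(\R^2)$ of (\ref{dirac}) such that
\begin{equation}\label{bsol}
\Psi_1=e^{i\tau(z-\zeta)^2/2}m_1,\quad\Psi_2=e^{-i\tau(\overline z-\overline\zeta)^2/2}m_2,\qquad (m_1,m_2)\to(1,0),\quad z\to\infty.
\end{equation}
The scattering data are
\[
h(\tau,\zeta)=\lim_{z\to\infty}\overline z\,m_2(z).
\]
The function $h^*$ is defined in the same way for the system with $(\overline r,\overline q)$ in place of $(q,r)$. The solutions of that system are the pairs $(\overline\Psi_2,\overline\Psi_1)$, where $\Psi$ solves (\ref{dirac}).

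We say that a set $\mathcal E\subset\C$ has {\it density zero} if the area of $\mathcal E\cap\{|k|<R\}$ is $o(R^2)$ as $R\to\infty$.

\begin{theorem}\label{main}
Let $v$ be admissible. Then the following statements hold.
\begin{itemize}
\item For all large $|k|$, the Faddeev solution exists and is unique. Outside $\cO$ it is the only harmonic function that satisfies (\ref{fad}) and has Cauchy data in $\mathcal C_v$.
\item For all $k$ outside a set $\mathcal E$ of density zero, $\psi=e^W$ with $W\in H^1_{loc}$.
\item If $k\notin\mathcal E$, then for all large $\tau$ and all $\zeta\in\C$ the Bukhgeim solutions of both systems exist and are unique. Their values outside $\cO$, and hence $h$ and $h^*$, are determined by $\mathcal C_v$.
\item For $k\notin\mathcal E$, in the sense of distributions,
\begin{equation}\label{rec}
r=\lim_{\tau\to\infty}\tau h(\tau,\cdot),\qquad \overline q=\lim_{\tau\to\infty}\tau h^*(\tau,\cdot),\qquad v=4(qr-\db q)\ \text{ in }B.
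\end{equation}
\end{itemize}
In particular, if $v_1,v_2$ are admissible and $\mathcal C_{v_1}=\mathcal C_{v_2}$, then $v_1=v_2$.
\end{theorem}

\begin{theorem}\label{cex}
Let $\cO=\{|x|<3\}$ and $D=\{|x|<1\}$. There is a function $v\leq0$, supported in $\{1\leq|x|\leq2\}$, with the following properties.
\begin{itemize}
\item $v\in L(\log L)^\gamma$ for every $\gamma<1$.
\item $v$ is form-bounded, and (\ref{gar}) holds for every $a>1$ with some $b=b(a)$.
\item For every bounded $\widetilde v\geq0$ that vanishes outside $D$ and every $f\in H^{1/2}(\partial\cO)$, the Dirichlet problem for $-\Delta+v+\widetilde v$ with the data $f$ has a unique solution in $H^1(\cO)$. Moreover, $\Lambda_{v+\widetilde v}=\Lambda_v$.
\end{itemize}
\end{theorem}

{\bf Remark 1.} Let $\Omega$ be a bounded Lipschitz domain, and let $v_1,v_2\in L\log L(\Omega)$ have the same weak Dirichlet-to-Neumann map on $\partial\Omega$. Extend them by zero to a disc $\cO\supset\overline\Omega$. A solution for $v_1$ in $\cO$ becomes a solution for $v_2$ if it is replaced in $\Omega$ by the solution for $v_2$ with the same trace. Hence $\mathcal C_{v_1}=\mathcal C_{v_2}$ and $v_1=v_2$. An energy $E$ is included by changing $v$ to $v-E$ in $\Omega$. Together with Theorem \ref{cex}, this shows that {\it uniqueness in $L(\log L)^\gamma$ holds if and only if $\gamma\geq1$}.

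{\bf Remark 2.} The set $\mathcal E$ depends on $v$, but one does not need to know it: $v$ is the only distribution that (\ref{dia}) returns for all $k$ outside a set of density zero. If $v\in L^p$, $p>1$, every large $k$ can be used, since $e^{-kz}\psi\to1$ uniformly as $k\to\infty$ (see \cite{N,F}).

{\bf Remark 3.} We do not treat the value $a=1$, for which $\Lambda_v$ need not exist in the $H^1$ setting. For example, the potential equal to $-(2|x|\ln|x|)^{-2}$ for $|x|<1/2$ and to zero elsewhere satisfies (\ref{gar}) with $a=1$, by Hardy's inequality. Near the origin its radial solutions are spanned by $\sqrt t$ and $\sqrt t\ln t$, where $t=-\ln|x|$. No non-zero combination of them is in $H^1$.

\section{Proof of Theorem \ref{ric}}

We will use Trudinger's inequality $\|w\|_p\leq C\sqrt p\,\|w\|_{H^1}$, $p\geq2$. It implies that $e^{\pm w}$ is bounded in each $L^p_{loc}$, $p<\infty$, when $w$ is bounded in $H^1$, and that
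\begin{equation}\label{tru}
\|e^{-w}-1+w\|_1+\|e^{-w}-1+w\|\leq C\|w\|_{H^1}^2\qquad\text{if }\|w\|_{H^1}\leq1.
\end{equation}
Let $\cS$ be the Schwartz class, $P_t=e^{t\Delta}$, $Q=\R^2\times(0,1)$, and
\[
\|F\|_Y=\sup_{0<t<1}\|F(\cdot,t)\|+\|\nabla F\|_{L^2(Q)},
\]
where $\nabla$ acts in $x$. Ladyzhenskaya's inequality and the energy estimate for the heat equation give
\begin{equation}\label{en}
\|F\|_{L^4(Q)}\leq C\|F\|_Y,\qquad \|F\|_Y\leq C\|F(\cdot,0)\|+C\|(\partial_t-\Delta)F\|_{L^{4/3}(Q)}.
\end{equation}

\begin{lemma}\label{heat}
Let $\sigma\in\cS$, and let $\|\nabla\sigma\|$ be smaller than a suitable absolute constant. Then $P_te^\sigma=e^{\sigma_t}$ with $\sigma_t\in\cS$. For $f\in\cS$, the function $f^\sigma=e^{-\sigma_t}P_t(e^\sigma f)$ satisfies
\begin{equation}\label{com}
\|f^\sigma\|_Y\leq C\|f\|,\qquad \|f^\sigma-P_tf\|_Y\leq C\|\nabla\sigma\|\,\|f\|.
\end{equation}
Moreover, $\nabla\sigma_t=(\nabla\sigma)^\sigma$.
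\end{lemma}

{\bf Proof.} The $BMO$ norm of $\sigma$ does not exceed $C\|\nabla\sigma\|$. By the John--Nirenberg inequality, $(P_t|e^{\sigma-m}-1|)(x)\leq1/2$, where $m$ is the mean of $\sigma$ over the disc of radius $\sqrt t$ centered at $x$. Hence $P_te^\sigma$ has no zeros, and its logarithm $\sigma_t$ that vanishes at infinity belongs to $\cS$. Differentiation gives $\nabla\sigma_t=(\nabla\sigma)^\sigma$ and
\begin{equation}\label{hc}
\partial_t\sigma_t=\Delta\sigma_t+(\nabla\sigma_t)^2,\qquad(\partial_t-\Delta)f^\sigma=2\nabla\sigma_t\cdot\nabla f^\sigma.
\end{equation}
By (\ref{en}) and the H\"older inequality,
\[
\|f^\sigma-P_tf\|_Y\leq C\|\nabla\sigma_t\|_Y\|f^\sigma\|_Y.
\]
The same holds on each time interval $(0,T)$, $T\leq1$. Take $f=\nabla\sigma$ first. The $Y$-norm $y(T)$ of $\nabla\sigma_t$ on $(0,T)$ is continuous in $T$, starts from $\|\nabla\sigma\|$, and satisfies $y\leq C\|\nabla\sigma\|+Cy^2$. Therefore $y(1)\leq C\|\nabla\sigma\|$, and (\ref{com}) follows.
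\qed

The next lemma contains the main estimate. It concerns smooth potentials, but its constants depend only on $a$.

\begin{lemma}\label{key}
There are constants $\delta>0$ and $C$, depending only on $a<1$, with the following property. Let $v=\mu+g$, where $\mu,g\in C_0^\infty$, and let
\begin{equation}\label{small}
\|\mu\|_1\leq\delta^2,\qquad\|g\|_{H^{-1}}\leq\delta,\qquad\Re\int v|\varphi|^2\geq-a\|\varphi\|^2_{H^1},\quad\varphi\in H^1.
\end{equation}
Then the solution $u\in1+H^1$ of $(-\Delta+v+1)u=1$ has the form $u=e^w$, $w\in\cS$, and
\[
\|w\|_{H^1}+\|u-1\|_{H^1}\leq C.
\]
\end{lemma}

{\bf Proof.} The solution exists and is unique by the Lax--Milgram lemma. By elliptic regularity and exponential decay, $u-1\in\cS$. In Steps 1--4 we assume that $u=e^w$ with $w=\alpha+i\beta\in\cS$, so that
\begin{equation}\label{R}
\Delta w+(\nabla w)^2=v+1-e^{-w}.
\end{equation}
This assumption is removed in Step 5. The constants $C$ below do not depend on $\delta$ when $\delta$ is small.

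{\it Step 1: large values of $|u|$.} The real part of (\ref{R}) reads
\[
-\Delta|u|+(\Re v+1+|\nabla\beta|^2)|u|=\cos\beta.
\]
Multiplication by $y=(|u|-1)_+$ gives
\[
\|y\|_{H^1}^2+\int|\nabla\beta|^2|u|y\leq-\Re\int v\,(y^2+y).
\]
Fix $\lambda>1$ with $a\lambda^2<1$, and put $\widetilde y=\min(\lambda y,y+\frac12)$. Then $\|\widetilde y\|_{H^1}\leq\lambda\|y\|_{H^1}$, and $y^2+y-\widetilde y^2$ is a bounded Lipschitz function of $y$ that vanishes at $y=0$. By (\ref{small}), the right-hand side above is at most $a\lambda^2\|y\|^2_{H^1}+C\delta^2+C\delta\|y\|_{H^1}$. Thus
\begin{equation}\label{up}
\|y\|_{H^1}^2+\int|\nabla\beta|^2|u|y\leq C\delta^2.
\end{equation}

{\it Step 2: the real part of the potential.} Let $u^0$ be the solution that corresponds to the potential $\Re v$, which also satisfies (\ref{small}). Testing the equation with the negative part of $u^0$ shows that $u^0\geq0$. At a zero of $u^0$ we would have $\Delta u^0=-1$, which is impossible at a minimum. Hence $u^0=e^{\alpha^0}$ with a real $\alpha^0\in\cS$.

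Step 1 gives $\|(\alpha^0)_+\|_{H^1}\leq C\delta$. Next, we multiply equation (\ref{R}) for $\alpha^0$ by $(1-e^{\alpha^0})_+$ and obtain
\[
\int_{\alpha^0<0}\left(|\nabla\alpha^0|^2+e^{\alpha^0}+e^{-\alpha^0}-2\right)=\Re\int v\,(1-e^{\alpha^0})_+\leq\delta^2+\delta\|(\alpha^0)_-\|_{H^1}.
\]
Since $e^s+e^{-s}-2\geq s^2$, it follows that
\begin{equation}\label{a0}
\|\alpha^0\|_{H^1}\leq C\delta.
\end{equation}

{\it Step 3: a one-sided bound.} Put
\[
X=\|w\|_{H^1},\qquad\eta=\delta+X^2,\qquad Z=P_t\Delta w.
\]
In this step and the next one we assume that $X\leq\varepsilon_1$, where $\varepsilon_1$ is a small constant. By (\ref{R}),
\[
(1-\Delta)w=(\nabla w)^2-v+(e^{-w}-1+w).
\]
The operator $(1-\Delta)^{-1}$ maps $L^1$ and $H^{-1}$ into $L^2$. Hence (\ref{tru}) gives
\begin{equation}\label{low}
\|w\|+\|1-e^{-w}\|\leq C\eta.
\end{equation}
Since $\|\nabla w\|^2=\|\nabla P_1w\|^2+2\|Z\|^2_{L^2(Q)}$, we have
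\begin{equation}\label{XZ}
\|Z\|_{L^2(Q)}\leq X,\qquad X^2\leq2\|Z\|_{L^2(Q)}^2+C\eta^2.
\end{equation}

Let $\sigma=\alpha+\alpha^0$ and $d=\alpha-\alpha^0$. We subtract the equation for $\alpha^0$ from the real part of (\ref{R}):
\[
e^{-\sigma}\dv(e^\sigma\nabla d)=|\nabla\beta|^2+\kappa\geq\kappa,\qquad\kappa=e^{-\alpha^0}-\Re e^{-w}.
\]
Here $\|\kappa\|\leq C\eta$ by (\ref{a0}) and (\ref{low}). Since $\sigma$ is real, the map $f\mapsto f^\sigma$ preserves inequalities. Therefore $J=(\nabla d)^\sigma$ satisfies
\[
\dv J+\nabla\sigma_t\cdot J\geq\kappa^\sigma.
\]
By Lemma \ref{heat} and (\ref{en}), the $L^2(Q)$-norms of $\dv J-P_t\Delta d$ and $\nabla\sigma_t\cdot J$ are at most $C(X+\delta)^2\leq C\eta$. The norms of $\kappa^\sigma$ and $P_t\Delta\alpha^0$ are also at most $C\eta$. As $\Re Z=P_t\Delta d+P_t\Delta\alpha^0$, we conclude that
\begin{equation}\label{sign}
\|(\Re Z)_-\|_{L^2(Q)}\leq C\eta.
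\end{equation}

{\it Step 4: the a priori estimate.} By (\ref{low}), we can write $g+1-e^{-w}=\dv G+G_0$, where $G,G_0\in\cS$ and $\|G\|+\|G_0\|\leq C\eta$. Then
\[
\Delta u=uf+\dv(uG)+uG_0,\qquad f=\mu-G\cdot\nabla w,\qquad\|f\|_1\leq\delta^2+C\eta X.
\]
We use Lemma \ref{heat} with $\sigma=w$ and put $H=f^w$. Applying $e^{-w_t}P_t$ to the last equation, we get
\[
\Delta w_t+(\nabla w_t)^2=H+\dv G^w+\nabla w_t\cdot G^w+G_0^w.
\]
Hence (\ref{en}) and (\ref{com}) imply that
\begin{equation}\label{HZ}
\|\nabla w_t\|^2_{L^4(Q)}+\|\Delta w_t-Z\|_{L^2(Q)}+\|H-Z\|_{L^2(Q)}\leq C\eta.
\end{equation}

The function $e^{w_t}H=P_t(uf)$ solves the heat equation, and so its modulus is a subsolution. On the other hand, by (\ref{hc}),
\[
(\partial_t+\Delta)e^{-w_t}=-2\Delta w_t\,e^{-w_t},
\]
\[
(\partial_t+\Delta)e^{-\Re w_t}=\left(-2\Re\Delta w_t+|\nabla\Im w_t|^2\right)e^{-\Re w_t}.
\]
We pair $e^{w_t}H$ with $e^{-w_t}$, and its modulus with $e^{-\Re w_t}$. This gives
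\[
\frac d{dt}\int H=-2\int H\Delta w_t,\qquad\frac d{dt}\int|H|\leq\int|H|\left(-2\Re\Delta w_t+|\nabla w_t|^2\right).
\]
The integral of $|H|-\frac12\Re H$ is non-negative at $t=1$ and does not exceed $\frac32\|f\|_1$ at $t=0$. Consequently,
\[
\int_Q\left(2|H|\Re\Delta w_t-\Re(H\Delta w_t)\right)\leq\tfrac32\|f\|_1+\int_Q|H||\nabla w_t|^2.
\]
We replace $H$ and $\Delta w_t$ by $Z$, using (\ref{XZ}) and (\ref{HZ}):
\[
\int_Q\left(2|Z|\Re Z-\Re(Z^2)\right)\leq C\eta(X+\eta).
\]
Every complex number $Z$ satisfies
\[
2|Z|\Re Z-\Re(Z^2)=|Z|^2+2\Re Z\,(|Z|-\Re Z)\geq|Z|^2-4|Z|(\Re Z)_-.
\]
Thus (\ref{sign}) and (\ref{XZ}) yield $X^2\leq C\eta(X+\eta)$, and so $X\leq C(\delta+X^2)$. If $\varepsilon_1$ is small enough, this means that
\begin{equation}\label{apr}
\|w\|_{H^1}\leq\varepsilon_1\quad\text{implies}\quad\|w\|_{H^1}\leq C_1\delta.
\end{equation}
We now fix $\delta$ so small that, in addition, $C_1\delta<\varepsilon_1$.

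{\it Step 5: absence of zeros.} The potentials $sv$, $0\leq s\leq1$, satisfy (\ref{small}). For the corresponding solutions $u_s$, the function $u_s-1$ is continuous in $s$ in every Sobolev space $H^m$. If $u_s$ has no zeros, then it has a logarithm in $\cS$. The same is then true for nearby values of $s$, and the logarithm is continuous in $s$ in $H^1$.

Let $\Sigma$ be the set of $s$ for which $u_s$ has no zeros and $\|\ln u_s\|_{H^1}\leq C_1\delta$. It contains $0$, and it is open in $[0,1]$ by (\ref{apr}). If $s$ is a limit point of $\Sigma$, then $1/u_s\in L^2_{loc}$ by Trudinger's inequality and Fatou's lemma. A Lipschitz function in the plane with this property has no zeros. Hence $\Sigma$ is closed, and $1\in\Sigma$.

It remains to estimate $u-1$. Where $|u|\leq2$, we have $|u-1|\leq2|w|$ and $|\nabla u|\leq2|\nabla w|$. Where $|u|>2$, we have $|u-1|\leq3y$ and $|\nabla u|^2\leq|\nabla y|^2+2|\nabla\beta|^2|u|y$, and (\ref{up}) applies.
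\qed

Let us complete the proof of Theorem \ref{ric}. Write $v=\mu+g$ with compactly supported $\mu\in L^1$ and $g\in H^{-1}$. After moving a smooth part of $\mu$ into $g$, we have $\|\mu\|_1\leq\delta^2$. The scaling $v\mapsto\varepsilon^2v(\varepsilon x)$ preserves $\|\mu\|_1$ and $a$, and replaces $b$ by $\varepsilon^2b$. It also replaces $\|g\|^2_{H^{-1}}$ by a constant multiple of
\[
\int\frac{\varepsilon^2|\widehat g(\xi)|^2}{1+\varepsilon^2|\xi|^2}\,d\xi,
\]
which tends to zero with $\varepsilon$. Thus, after scaling, the convolutions $v_n$ of $v$ with non-negative mollifiers satisfy (\ref{small}). They converge to $v$ in $L^1+H^{-1}$.

Let $u_n=e^{w_n}$ be given by Lemma \ref{key}. Along a subsequence, $w_n\to w$ and $u_n-1\to u-1$ weakly in $H^1$ and a.e., and $u=e^w$. From now on, $\theta$ denotes a fixed function in $C_0^\infty(-2,2)$ with $0\leq\theta\leq1$ and $\theta=1$ on $[-1,1]$.

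Let $\phi\in\cA$ have compact support, and let $u\phi\in\cA$. We multiply the equation for $u_n$ by $\phi\,\theta_n$, where $\theta_n=\theta(|u_n|/N)$:
\[
\int\theta_n\left(\nabla u_n\cdot\nabla\phi+(u_n-1)\phi\right)+\langle v_n,u_n\theta_n\phi\rangle=-\int\phi\nabla u_n\cdot\nabla\theta_n.
\]
The right-hand side is $O(1/N)$ uniformly in $n$. We let $n\to\infty$ and then $N\to\infty$, using (\ref{bc}) both times. This shows that $u$ solves $(-\Delta+v)u=1-u$ in the sense of (\ref{sol}).

Now take $\phi=\varphi\chi_\epsilon/u$, where $\varphi\in C_0^\infty$ and $\chi_\epsilon=|u|^2/(|u|^2+\epsilon)$. Both $\phi$ and $u\phi$ are in $\cA$, and we get
\[
\int\left(\nabla w\cdot\nabla(\varphi\chi_\epsilon)-(\nabla w)^2\varphi\chi_\epsilon+(1-e^{-w})\varphi\chi_\epsilon\right)+\langle v,\varphi\chi_\epsilon\rangle=0.
\]
As $\epsilon\to0$, we have $\chi_\epsilon\to1$ a.e. and $|\nabla\chi_\epsilon|\leq2(1-\chi_\epsilon)|\nabla w|\to0$ in $L^2$. Hence (\ref{miura}) holds with $c=e^{-w}-1\in L^2$.

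Outside $\supp v$, the function $u$ is smooth. It has no zeros there since $1/u\in L^2_{loc}$, and so $w$ is smooth there as well. We undo the scaling and multiply $w$ by a function from $C_0^\infty(\cO)$ that equals one near $\supp v$. The new function $c=v-\Delta w-(\nabla w)^2$ is in $L^2$ and has compact support in $\cO$.
\qed

\section{Proof of Theorem \ref{main}}

Let $w,c$ be as in Theorem \ref{ric}, and let
\[
L=\Delta+2\nabla w\cdot\nabla-c.
\]
We denote by $\db^{-1}$ and $\partial^{-1}$ the convolutions with $1/(\pi z)$ and $1/(\pi\overline z)$. By the Hardy--Littlewood--Sobolev inequality, they are bounded from $L^{4/3}$ to $L^4$, and so is the convolution with $1/|z|$. The Beurling transform $S=\partial\db^{-1}$ is bounded in $L^p$, $1<p<\infty$.

\begin{lemma}\label{gauge}
Let $\Omega$ be a disc containing $\cO$, or the plane. If $U\in W^{1,p}_{loc}(\Omega)$ for some $p>2$ and $LU=0$, then $e^wU$ solves (\ref{eq}) in $\Omega$. Conversely, if $u$ solves (\ref{eq}) in $\Omega$, then $U=e^{-w}u\in W^{1,p}_{loc}(\Omega)$ for all $p<\infty$, and $LU=0$.
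\end{lemma}

{\bf Proof.} Let $U\in W^{1,p}_{loc}$, $p>2$. Then $u=e^wU\in H^1_{loc}$, since $U$ is continuous and $e^w\in H^1_{loc}$. For $\phi$ as in (\ref{sol}), we apply (\ref{miura}) to $u\phi\in\cA$ and obtain
\begin{equation}\label{fact}
\begin{split}
\int\nabla u\cdot\nabla\phi+\langle v,u\phi\rangle&=\int\big((\nabla u-u\nabla w)\cdot(\nabla\phi-\phi\nabla w)+cu\phi\big)\\
&=-\langle LU,e^w\phi\rangle.
\end{split}
\end{equation}
The last pairing makes sense because $e^w\phi\in W^{1,s}$ for all $s<2$. This proves the first statement.

Let $u$ be a solution, and let $\chi\in C_0^\infty(\Omega)$ equal one near the supports of $w$ and $c$. For each $M$ we have $(-\Delta+v+M)(\chi u)=f$, where $f\in L^2$ has compact support.

Fix $s\in(1,2)$. The embedding $W^{2,s}\subset W^{1,2s/(2-s)}$ shows that the norm of $(2\nabla w\cdot\nabla-c)(M-\Delta)^{-1}$ in $L^s$ is at most $C(\|\nabla w\|+\|c\|)$ for $M\geq1$. This norm tends to zero as $M\to\infty$ if the coefficients are bounded, and hence in general, by density. Thus for large $M>b$ the equation $(M-L)U=e^{-w}f$ has a solution $U\in W^{2,s}(\R^2)$.

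By (\ref{fact}), the function $e^wU\in H^1$ solves the same equation as $\chi u$. Such a solution is unique (Appendix, part I), so $\chi u=e^wU$. Since $s<2$ is arbitrary, and $u$ is harmonic outside $\supp v$, the required regularity follows. Finally, $L(e^{-w}u)=0$ near the supports of $w$ and $c$ because $f=Mu$ there, and elsewhere because $L=\Delta$.
\qed

\begin{lemma}\label{lfad}
The Faddeev solution exists and is unique for large $|k|$. For $k$ outside a set of density zero, $\psi=e^W$ with $W-w\in W^{1,4}_{loc}$.
\end{lemma}

{\bf Proof.} Let $K\leq|k|\leq2K$, where $K$ is large. We rescale so that $1\leq|k|\leq2$, and $w,c$ become $w_K(z)=w(z/K)$ and $c_K(z)=K^{-2}c(z/K)$. Fix $\rho\in C_0^\infty$ with $\int\rho=1$, and put $l=\rho*w_K$ and $w'=w_K-l$. Both functions have compact support.

We look for $\psi=e^{w_K}U$ with $U=e^{kz-l}(1+m)$. The equation $LU=0$ takes the form
\begin{equation}\label{m}
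(\partial+k)\db m=(f_1+f_2)(1+m)-\partial w'\,\db m-\db w'\,\partial m,
\end{equation}
where
\[
f_1=\tfrac14c_K+\partial w'\,\db l+\db w_K\,\partial l,\qquad f_2=\partial\db l-k\db w'.
\]
By Lemma \ref{gauge} and interior estimates for (\ref{m}) near infinity, the Faddeev solutions correspond exactly to the solutions $m\in W^{1,4}(\R^2)$ of (\ref{m}).

The quantities $\|\nabla w'\|$, $\|\nabla l\|_4$ and $\|\partial\db l\|$ are at most $C\|\nabla w_K\|=C\|\nabla w\|$. They tend to zero as $K\to\infty$ if $w\in C_0^\infty$, and hence for every $w\in H^1$. Also, $\|c_K\|_{4/3}=K^{-1/2}\|c\|_{4/3}$. Therefore, uniformly in $k$,
\begin{equation}\label{zero}
\|\nabla w'\|+\|f_1\|_{4/3}+\|f_2\|\to0,\qquad K\to\infty.
\end{equation}

Let $(\partial+k)^{-1}=e^{-kz+\overline{kz}}\,\partial^{-1}e^{kz-\overline{kz}}$; the exponentials here have modulus one. As in \cite{N}, put
\[
\mathcal G_k=k^{-1}\left(\db^{-1}-S(\partial+k)^{-1}\right).
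\]
Then $\db\mathcal G_k=(\partial+k)^{-1}$ and $\partial\mathcal G_k=S(\partial+k)^{-1}$. Thus $\mathcal G_k$ is a right inverse of $(\partial+k)\db$, and it is bounded from $L^{4/3}$ to $W^{1,4}\subset L^\infty$ uniformly in $1\leq|k|\leq2$. The symbol of $(\partial+k)\db$ vanishes at two points only, so this operator has no kernel in $L^4$.

Hence (\ref{m}) is equivalent to the equation obtained by applying $\mathcal G_k$ to its right-hand side. By (\ref{zero}) and the H\"older inequality, the terms containing $m$ define an operator in $W^{1,4}$ whose norm tends to zero. So for large $K$ there is a unique solution, and
\begin{equation}\label{minf}
\|m\|_\infty\leq C\|f_1\|_{4/3}+C\|\mathcal G_kf_2\|_{W^{1,4}}.
\end{equation}

Since $f_2=\db((\partial+k)l-kw_K)$, the Fourier transform of $\mathcal G_kf_2$ equals $p(\xi,k)\widehat{w_K}(\xi)$, where
\[
p(\xi,k)=\widehat\rho(\xi)-\frac{k}{k+i\overline\xi/2},\qquad\xi=\xi_1+i\xi_2.
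\]
The function $(1+|\xi|)|p|$ is bounded by $C|\xi|$ for $|\xi|\leq1$, by $C/|k+i\overline\xi/2|$ for $1\leq|\xi|\leq8$, and by $C$ for $|\xi|\geq8$. The power $4/3$ of the singularity is integrable in $k$. Thus the Hausdorff--Young inequality gives
\[
\int_{1\leq|k|\leq2}\|\mathcal G_kf_2\|^{4/3}_{W^{1,4}}\,dk_1dk_2\leq C\|\min(1,|\xi|)\,\widehat{w_K}\|_{4/3}^{4/3}.
\]
By the H\"older inequality, the norm on the right is at most $C\|\nabla w\|$, and it is $O(K^{-1/2})$ if $w\in C_0^\infty$. So it tends to zero for every $w\in H^1$.

By (\ref{minf}) and Chebyshev's inequality, $\|m\|_\infty<1/2$ outside a subset of the ring $1\leq|k|\leq2$ whose area tends to zero as $K\to\infty$. For such $k$ we have $\psi=e^W$ with $W=kz+w'+\ln(1+m)$.
\qed

This proves the first two statements of the theorem; the description of $\psi$ outside $\cO$ follows from its uniqueness. Fix $k\notin\mathcal E$. The function $U_*=e^{W-w}$ is continuous, has no zeros, and satisfies $LU_*=0$. By Lemma \ref{gauge}, it belongs to $W^{1,p}_{loc}$ for all $p<\infty$. The product rule gives
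\begin{equation}\label{W}
v=\Delta W+(\nabla W)^2,\qquad L(U_*F)=U_*(\Delta F+2\nabla W\cdot\nabla F)
\end{equation}
for $F\in W^{1,p}_{loc}$, $p>2$. The first identity is the formula for $v$ in (\ref{rec}). The second one shows that Lemma \ref{gauge} remains true with $(W,0)$ in place of $(w,c)$.

\begin{lemma}\label{ldir}
A pair $\Psi$ is a solution of (\ref{dirac}), (\ref{qr}) in $L^4_{loc}(B)$ if and only if
\begin{equation}\label{Psi}
\Psi_1=\psi\,\partial(u/\psi),\qquad\Psi_2=\psi\,\db(u/\psi),
\end{equation}
where $u$ solves (\ref{eq}) in $B$.
\end{lemma}

{\bf Proof.} If $u$ is a solution, then $F=u/\psi\in W^{1,p}_{loc}$ for all $p<\infty$, and
\begin{equation}\label{F}
\partial\db F=r\,\partial F+q\,\db F.
\end{equation}
Hence the pair (\ref{Psi}) is in $L^4_{loc}$, and $\db\Psi_1=e^W(\partial\db F-r\,\partial F)=q\Psi_2$. The second equation is verified in the same way.

Conversely, a solution $\Psi\in L^4_{loc}$ belongs to $W^{1,4/3}_{loc}$, and
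\[
\db(e^{-W}\Psi_1)=e^{-W}(r\Psi_1+q\Psi_2)=\partial(e^{-W}\Psi_2).
\]
Since $B$ is simply connected, there is $F\in W^{1,3}_{loc}(B)$ with $\partial F=e^{-W}\Psi_1$ and $\db F=e^{-W}\Psi_2$. It satisfies (\ref{F}), and so $u=\psi F$ is a solution of (\ref{eq}).
\qed

The functions $\psi$, $q$, $r$ are already known outside $\cO$. By Lemma \ref{ldir}, a solution $\Psi$ of (\ref{dirac}) outside $\overline\cO$ extends to a solution in the plane if and only if in $B\setminus\overline\cO$ it has the form (\ref{Psi}), where $u$ is harmonic and has Cauchy data in $\mathcal C_v$. This condition and (\ref{bsol}) form a linear problem outside $\cO$ that involves only known quantities. If the Bukhgeim solution exists and is unique, then its restriction is the only solution of this problem. So it remains to prove the following lemma, which then applies to both pairs $(q,r)$ and $(\overline r,\overline q)$.

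\begin{lemma}\label{buk}
Let $q,r$ be arbitrary functions in $L^2$ that vanish outside $B$. Then the Bukhgeim solution exists and is unique for all large $\tau$ and all $\zeta\in\C$, and $\tau h(\tau,\cdot)\to r$ in the sense of distributions.
\end{lemma}

{\bf Proof.} Put $e_\tau=e^{i\tau\Re(z-\zeta)^2}$. It is shown in the Appendix, part III, that uniformly in $\zeta$
\begin{equation}\label{osc}
\|\db^{-1}(\overline e_\tau f)\|_4\leq
\begin{cases}C\tau^{-1/2}\|f\|_{W^{1,4/3}},&f\in W_0^{1,4/3}(B),\\ C(f)\,\tau^{-3/4},&f\in C_0^\infty(B).\end{cases}
\end{equation}
The same bounds hold with $\partial^{-1}$ in place of $\db^{-1}$, and with $e_\tau$ in place of $\overline e_\tau$.

For $f,g\in L^2(B)$, define an operator in $L^4(B)$ by
\[
T_{f,g}\,m=\db^{-1}\left(\overline e_\tau f\,\partial^{-1}(e_\tau gm)\right).
\]
Let $|T_{f,g}|$ be the operator obtained by replacing both kernels and all the factors by their moduli. It does not depend on $\tau$ or $\zeta$, and its norm is at most $C_0\|f\|\|g\|$. By Liouville's theorem, the problem (\ref{dirac}), (\ref{bsol}) is equivalent to
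\[
m_1=1+Tm_1,\qquad m_2=\partial^{-1}(e_\tau rm_1),\qquad\text{where }T=T_{q,r}.
\]

We split $q=q_1+q_2$ with $q_1\in C_0^\infty(B)$ and $C_0\|q_2\|\|r\|\leq1/4$, and put $T_j=T_{q_j,r}$. The norm of $q_1\partial^{-1}(e_\tau rm)$ in $W^{1,4/3}$ is at most $C\|m\|_{L^4(B)}$. Hence $\|T_1\|\leq C\tau^{-1/2}$ by (\ref{osc}), and $\|T\|\leq1/2$ for large $\tau$. This proves existence and uniqueness.

We have $h=\pi^{-1}\int e_\tau rm_1$. Thus $\tau h=E_\tau r+R_\tau(r,r)$, where
\[
E_\tau f(\zeta)=\frac\tau\pi\int e_\tau f\,dx,\qquad R_\tau(f,g)(\zeta)=\frac\tau\pi\int e_\tau f\,(I-T)^{-1}T_{q,g}1\,dx.
\]
The operator $E_\tau$ is the Fourier multiplier $e^{-i(\xi_1^2-\xi_2^2)/(4\tau)}$. Therefore $E_\tau r\to r$ in $L^2$, and $\|E_\tau\varphi\|_\infty\leq C\|\widehat\varphi\|_1$.

Fix $\varphi\in C_0^\infty$. We claim that
\begin{equation}\label{unif}
\left|\int\varphi\,R_\tau(f,g)\right|\leq C\|f\|\|g\|,\qquad f,g\in L^2(B),
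\end{equation}
with $C$ independent of large $\tau$. Let $A=(I-T_2)^{-1}$. Then
\[
(I-T)^{-1}=A+AT_1A+AT_1AT_1(I-T)^{-1}.
\]
The last operator has norm $O(1/\tau)$, so its contribution satisfies (\ref{unif}).

In the other two terms we expand $A$ in powers of $T_2$. Each term of the resulting series is an absolutely convergent integral over points $z_0,\dots,z_{2n}$. It depends on $\zeta$ only through the factor $\exp(i\tau\Re\sum(-1)^j(z_j-\zeta)^2)$. With $\omega=\sum(-1)^jz_j$, we have
\[
\sum(-1)^j(z_j-\zeta)^2=(\omega-\zeta)^2+\sum(-1)^jz_j^2-\omega^2.
\]
So integration of this factor against $\tau\varphi(\zeta)/\pi$ gives a number of modulus $|E_\tau\varphi(\omega)|\leq C\|\widehat\varphi\|_1$. After this integration we pass to moduli and sum the series. With $\widetilde A=(I-|T_2|)^{-1}$, the two terms contribute at most
\[
C\|\widehat\varphi\|_1\int|f|\,\big(\widetilde A+\widetilde A|T_1|\widetilde A\big)|T_{q,g}|1\,dx\leq C\|f\|\|g\|.
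\]
This proves (\ref{unif}).

Now let $f,g\in C_0^\infty(B)$, and put $\widetilde m=(I-T)^{-1}T_{q,g}1$. By (\ref{osc}), $\|\widetilde m\|_{L^4(B)}\leq C\tau^{-3/4}$. Since $\widetilde m=T_{q,g}1+T\widetilde m$, transposition of $\db^{-1}$ gives
\[
R_\tau(f,g)=-\frac\tau\pi\int\db^{-1}(e_\tau f)\;\overline e_\tau q\;\partial^{-1}\big(e_\tau(g+r\widetilde m)\big)\,dx.
\]
Both Cauchy transforms here are $O(\tau^{-3/4})$ in $L^4$, and $q\in L^2$. Hence $R_\tau(f,g)=O(\tau^{-1/2})$ uniformly in $\zeta$. By (\ref{unif}) and the density of $C_0^\infty(B)$ in $L^2(B)$, we obtain $\int\varphi R_\tau(r,r)\to0$.
\qed

All four statements of Theorem \ref{main} are now proved. If $\mathcal C_{v_1}=\mathcal C_{v_2}$, we choose $k$ outside the union of the two sets of density zero. The two potentials then have the same $h$ and $h^*$, and $v_1=v_2$ by (\ref{rec}).
\qed

\section{Proof of Theorem \ref{cex}}

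The potential consists of narrow wells. Each well is close to a resonance and acts on the surrounding solution as a repulsive scatterer of fixed strength, although its integral is very small.

Consider the rings
\[
R_n=\left\{1+\tfrac1{n+1}<|x|<1+\tfrac1n\right\},\qquad n\geq1,
\]
and cut $R_n$ by rays into $8n^2$ equal cells. At the center of each cell we place a disc $B_j$ of radius $\rho_j=1/(20n^2)$. It lies inside the cell and in the middle third of the ring. For $B_j\subset R_n$, put
\[
\ell_j=5e^{\sqrt n},\qquad\varepsilon_j=\rho_je^{-\ell_j}.
\]
Let $s$ be the distance to the center of $B_j$, and let
\[
\phi_j=\begin{cases}1+\ln(s/\rho_j),&\varepsilon_j\leq s\leq\rho_j,\\[2pt] 1-\ell_j+\frac12(s^2/\varepsilon_j^2-1),&s\leq\varepsilon_j.\end{cases}
\]
We define $v=2/(\varepsilon_j^2\phi_j)$ in the discs $s<\varepsilon_j$, and $v=0$ elsewhere. Then $v\leq0$, $\phi_j\in C^1$, $\Delta\phi_j=v\phi_j$ in $B_j$, and
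\begin{equation}\label{vb}
|v|\leq\frac2{\varepsilon_j^2(\ell_j-1)}\quad\text{in }B_j,\qquad\int_{B_j}|v|\leq\frac{2\pi}{\ell_j-1}.
\end{equation}
Since $\ln(2+|v|)\leq C\ell_j$ in $B_j$, for $0\leq\gamma<1$ we have
\[
\int|v|\ln^\gamma(2+|v|)\leq C\sum_nn^2e^{-(1-\gamma)\sqrt n}<\infty.
\]
This proves the first statement.

In $B_j$ we write $u=u^\circ+u^\perp$, where $u^\circ$ is the average of $u$ over the circles $s=\text{const}$, and we denote by $u_j$ the value of $u^\circ$ on $\partial B_j$. This decomposition is orthogonal both for the Dirichlet integral and for the integral with the weight $v$. By (\ref{vb}) and Wirtinger's inequality on circles,
\begin{equation}\label{perp}
\int_{B_j}|v||u^\perp|^2\leq\frac2{\ell_j-1}\int_{B_j}\frac{|u^\perp|^2}{s^2}\leq\frac12\int_{B_j}|\nabla u^\perp|^2.
\end{equation}
Next, $|u^\circ(s)-u_j|^2\leq\frac1{2\pi}\ln(\rho_j/s)\int_{B_j}|\nabla u^\circ|^2$, and the integral of $\ln(\rho_j/s)$ over $s<\varepsilon_j$ equals $\pi\varepsilon_j^2(\ell_j+\frac12)$. Hence
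\[
\int_{B_j}|v||u^\circ|^2\leq(1+\ell_j^{-1/2})\frac{\ell_j+1/2}{\ell_j-1}\int_{B_j}|\nabla u^\circ|^2+C\ell_j^{-1/2}|u_j|^2.
\]
We have $|u_j|^2\leq C\int_{B_j}(|\nabla u|^2+\rho_j^{-2}|u|^2)$, and the numbers $\ell_j^{-1/2}\rho_j^{-2}$ are bounded. Therefore
\[
\int_{B_j}|v||u|^2\leq(1+C\ell_j^{-1/2})\int_{B_j}|\nabla u|^2+C\int_{B_j}|u|^2.
\]
For a given $a>1$, the first coefficient exceeds $a$ for finitely many discs only, and $v$ is bounded on their union. This proves the second statement. In particular, solutions can be understood in the usual weak sense.

Let us prove uniqueness for the Dirichlet problem. Suppose that $u\in H_0^1(\cO)$ solves the equation with the potential $v+\widetilde v$. Then $u^\circ$ is a regular radial solution in $B_j$, so $u^\circ=u_j\phi_j$. By Green's formula,
\[
\int_{B_j}\left(|\nabla u^\circ|^2+v|u^\circ|^2\right)=2\pi|u_j|^2.
\]
We test the equation with $\overline u$ and use (\ref{perp}):
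\[
\int_{\cO\setminus\bigcup B_j}|\nabla u|^2+\sum_j\left(2\pi|u_j|^2+\frac12\int_{B_j}|\nabla u^\perp|^2\right)\leq0.
\]
Hence $u=0$.

To complete the proof, we construct a solution that vanishes in $D$. It will serve for all $\widetilde v$ at once. Let $\Omega=\cO\setminus\overline D$, and let $\mathcal H$ be the Hilbert space of $y\in H^1(\Omega)$ with $\sum|y_j|^2<\infty$. By (\ref{perp}), the form
\[
\mathcal Q(y,\varphi)=\int_\Omega\nabla y\cdot\nabla\varphi+\sum_j\left(\int_{B_j}vy^\perp\varphi^\perp+2\pi y_j\varphi_j\right)
\]
is bounded on $\mathcal H$, and $\mathcal Q(y,\overline y)$ is coercive on the subspace $\mathcal H_0$ of functions that vanish on $\partial\cO$. So there is $y\in\mathcal H$ such that $y=f$ on $\partial\cO$ and $\mathcal Q(y,\varphi)=0$ for all $\varphi\in\mathcal H_0$. Radial test functions $\varphi\in H^1_0(B_j)$ show that $y^\circ=y_j$ in $B_j$.

Put
\[
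I_n=\int_{R_n}|\nabla y|^2+\sum_{B_j\subset R_n}|y_j|^2.
\]
After dilation by $n^2$, the cells form a family of uniformly Lipschitz domains. Thus the Poincar\'e inequality gives $\int_{R_n}|y|^2\leq Cn^{-4}I_n$. Let $\chi_n$ be a smooth radial function that decreases from one to zero across the outer third of $R_n$, is constant elsewhere, and satisfies $|\nabla\chi_n|\leq Cn^2$. It is constant on each $B_j$. From $\mathcal Q(y,\chi_n\overline y)=0$ and (\ref{perp}) we obtain
\[
\frac12\sum_{m>n}I_m\leq\int_{R_n}|\nabla y||y||\nabla\chi_n|\leq CI_n.
\]
Hence the tails of the series $\sum I_n$ decrease geometrically, and $I_n\leq Ce^{-\kappa n}$ with some $\kappa>0$. In particular, $\chi_ny\to0$ in $H^1(\Omega)$, so the trace of $y$ on $\partial D$ is zero.

Define $u=0$ in $D$, $u=y+y_j(\phi_j-1)$ in $B_j$, and $u=y$ elsewhere. Since $\|\phi_j-1\|^2_{H^1(B_j)}\leq C\ell_j$ and $\sum e^{\sqrt n}I_n<\infty$, we have $u\in H^1(\cO)$. In $B_j$ we have $u=y^\perp+y_j\phi_j$, and Green's formula gives
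\[
\int\left(\nabla u\cdot\nabla\varphi+vu\varphi\right)=\mathcal Q(y,\varphi)=0,\qquad\varphi\in C_0^\infty(\Omega).
\]
For $\varphi\in C_0^\infty(\cO)$, we apply this to $(1-\chi_n)\varphi$ and let $n\to\infty$. The term with $\nabla\chi_n$ is $O(n^2I_n^{1/2})$. The other terms containing $\chi_n$ tend to zero by dominated convergence, since $vu\in L^1$ and $u=0$ in $D$. Thus $(-\Delta+v)u=0$ in $\cO$. As $\widetilde vu=0$, the same function is the solution for $v+\widetilde v$, and $\Lambda_{v+\widetilde v}f=\Lambda_vf$.
\qed

\section{Appendix}

{\bf I. Properties of solutions.} Locality of (\ref{sol}) follows from a partition of unity. For $u_1,u_2\in H^1_{loc}$, put $\theta_N=\theta((|u_1|+|u_2|)/N)$. The functions $u_j\theta_N$ are locally in $\cA$. Moreover, $F\theta_N\to F$ in $H^1_{loc}$ as $N\to\infty$ if $F\in\cA$ or $F=u_j$.

Let $u_1,u_2$ be solutions, and let $\phi$ be a test function for $u_1+u_2$. Then $\phi\theta_N$ is a test function for both $u_1$ and $u_2$. We add the two identities and let $N\to\infty$, using (\ref{bc}). This shows that the notion of solution is linear.

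Now take $u_1=u$ and $u_2=0$. Suppose that $v$ is form-bounded, and let $v[\cdot,\cdot]$ be the continuous extension of $\langle v,\varphi_1\varphi_2\rangle$ to $H^1\times H^1$. On $\cA\times\cA$ it is given by the same formula. If $\phi$ and $u\phi$ are in $\cA$, then
\[
v[u,\phi]=\lim v[u\theta_N,\phi]=\lim\langle v,u\phi\theta_N\rangle=\langle v,u\phi\rangle.
\]
Hence a usual weak solution satisfies (\ref{sol}). The converse follows by taking $\phi=\varphi\theta_N$ with $\varphi\in C_0^\infty$. If $v$ and $vu$ are integrable, then (\ref{sol}) is equivalent to the equation in the sense of distributions: one direction follows by mollifying $\phi$, and the other by the same choice $\phi=\varphi\theta_N$.

Finally, let $u\in H^1(\R^2)$ solve $(-\Delta+v+M)u=0$ with $M>b$. Since $u\in H^1$ and $v$ has compact support, the test functions need not have compact support. Take $\phi=\overline u\min(1,N/|u|)^2$. Then $u\phi=\min(|u|,N)^2\in\cA$, and (\ref{gar}) gives
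\[
\Re\langle v,u\phi\rangle\geq-a\|\nabla u\|^2-b\|u\|^2.
\]
As $N\to\infty$, we have $\phi\to\overline u$ in $H^1$. Therefore $(1-a)\|\nabla u\|^2+(M-b)\|u\|^2\leq0$, and $u=0$.
\qed

{\bf II. Examples of admissible potentials.} By Trudinger's inequality and the duality between $L\log L$ and $\exp L$, we have
\[
\int|f||\varphi|^2\leq C\|f\|_{L\log L}\|\varphi\|^2_{H^1}
\]
for $f$ supported in $\cO$. Each $f\in L\log L$ is the sum of a bounded function and a function of arbitrarily small norm. Applied to $f=(\Re v)_-$, this gives (\ref{gar}) with any $a>0$.

A compactly supported measure is in the Kato class if
\[
\sup_x\int_{|x-y|<\varepsilon}\big|\ln|x-y|\big|\,d|v|(y)\to0,\qquad\varepsilon\to0.
\]
Then $\kappa_M=\|(M-\Delta)^{-1}|v|\|_\infty\to0$ as $M\to\infty$, and Schur's test gives $\int|\varphi|^2d|v|\leq\kappa_M(\|\nabla\varphi\|^2+M\|\varphi\|^2)$.

If $v\in H^{-s}$, $0<s<1$, we use the product estimate $\|\varphi_1\varphi_2\|_{H^s}\leq C\|\varphi_1\|_{H^t}\|\varphi_2\|_{H^t}$ with $t=(1+s)/2<1$. Interpolation between $L^2$ and $H^1$ gives (\ref{gar}) with any $a>0$.

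In the last two cases $v$ is form-bounded. A form-bounded $v$ with compact support belongs to $H^{-1}$, as one sees by taking $\varphi_2=1$ near $\supp v$.
\qed

{\bf III. Proof of (\ref{osc}).} This is the usual integration by parts away from the stationary point; compare \cite{B,BTW,CW}. Put
\[
\chi=\theta(\sqrt\tau\,|z-\zeta|),\qquad F=\frac{i(1-\chi)f}{\tau(\overline z-\overline\zeta)},\qquad d=\tau^{-1/2}+|z-\zeta|.
\]
Since $\db\,\overline e_\tau=-i\tau(\overline z-\overline\zeta)\overline e_\tau$, we have
\[
\db^{-1}(\overline e_\tau f)=\overline e_\tau F+\db^{-1}\big(\overline e_\tau(\chi f-\db F)\big).
\]
Hence
\[
\|\db^{-1}(\overline e_\tau f)\|_4\leq C\tau^{-1}\left(\|f/d\|_4+\|f/d^2\|_{4/3}+\|\nabla f/d\|_{4/3}\right).
\]
The first bound in (\ref{osc}) follows from $\|d^{-1}\|_\infty+\|d^{-2}\|_2\leq C\tau^{1/2}$ and the embedding $W^{1,4/3}\subset L^4$. The second one follows from $\|d^{-1}\|_4+\|d^{-2}\|_{4/3}\leq C\tau^{1/4}$. The other versions are obtained by conjugation and by changing the sign of the phase.
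\qed

\end{document}
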